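\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\theoremstyle{remark}
\newtheorem*{org}{Organization}

\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Sizes of short bases]{Sizes of short bases in Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20, 53C23, 11H06}
\keywords{Alexandrov spaces, short bases, fundamental groups, nonnegative curvature, flat tori}

\begin{abstract}
In this paper, we determine the order of growth in $n$ of the largest size of a Gromov short basis in dimension $n$ and nonnegative curvature.
The classical upper bound is exponential in $n$.
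We show that the correct order is $n\log n$:
(1) at every point of every such Alexandrov space, a short basis has at most $(2+o(1))\,n\log_2n$ elements;
(2) there is a flat torus all of whose short bases have at least $n\log_5n-4n$ elements.
We also give an estimate for negative lower curvature bounds.
The proof moves the generators of all scales to a single scale by contracting along geodesics in the intermediate quotients.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Main results}\label{sec:main}
Short bases were introduced by Gromov \cite{G1} and are a basic tool for studying fundamental groups under a lower curvature bound.
Let $\Gamma$ be a discrete group of isometries of a space $X$, for instance the deck group of a universal cover, and let $p\in X$.
A short basis at $p$ is chosen greedily: at each step, one adds an element that moves $p$ the least among those outside the subgroup generated so far.
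See \S\ref{sec:pre} for the precise definition.

If $X$ has dimension $n$ and nonnegative curvature, then Gromov's argument shows that the procedure stops after at most $3^n$ steps.
On the other hand, the standard examples, such as the lattice $\mathbb Z^n$ and the reflection group of a cube, need only a number of steps linear in $n$.
This leaves the problem of how large a short basis can be.
Our main result is that the answer is neither exponential nor linear.

\begin{thm}\label{thm:main}
The following hold for every $n\ge1$:
\begin{enumerate}
\item Let $X$ be an $n$-dimensional Alexandrov space of nonnegative curvature, $\Gamma$ a discrete group of isometries of $X$, and $p\in X$.
Then the number $r$ of elements of any short basis of $\Gamma$ at $p$ satisfies
\[2^r\le(12r^2)^n.\]
In particular, $r\le2n\log_2n+O(n\log\log n)$ as $n\to\infty$.
\item There is a flat $n$-torus such that every short basis of its fundamental group, at every point, has at least $n\log_5n-4n$ elements.
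\end{enumerate}
\end{thm}

Thus the maximal size of a short basis has order $n\log n$, both for Riemannian manifolds and for Alexandrov spaces.
In (1), the action need not be free or cocompact.

For a negative lower curvature bound, we have the following.

\begin{thm}\label{thm:neg}
Let $X$ be an $n$-dimensional Alexandrov space with curvature $\ge-1$, $\Gamma$ a discrete group of isometries of $X$, $p\in X$, and $L>0$.
Then any short basis of $\Gamma$ at $p$ has at most
\[12\,n\,\lceil\log_2(16n)\rceil\,e^{2nL}\]
elements that move $p$ by distance $\le L$.
\end{thm}

\subsection{Related results}\label{sec:rel}
Let us compare these statements with earlier ones.
Gromov \cite{G1} observed that the directions from $p$ to its images under a short basis make pairwise angles $\ge\pi/3$.
The size of the basis is therefore at most the kissing number of $\mathbb R^n$.
The same argument works in Alexandrov spaces (see \cite{KPT}).
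Since kissing numbers grow exponentially (\cite[Ch.~1]{CS}), the angle condition alone cannot give a subexponential estimate.
For curvature $\ge-1$, the resulting bound remains exponential in $n$ however small $L$ is, whereas Theorem \ref{thm:neg} is polynomial in $n$ for $L=O(n^{-1}\log n)$.
We do not know of an earlier subexponential bound for short bases at an arbitrary point, even for Riemannian manifolds.

Under a lower Ricci curvature bound, the situation is different:
\begin{itemize}
\item (Kapovitch--Wilking \cite{KW}) Near any given point there is \emph{some} point at which the number of short generators of bounded length is uniformly bounded.
The proof is by compactness and gives no explicit constant.
It was extended to RCD spaces by Santos-Rodr\'iguez--Zamora \cite{SZ}.
\item (Bru\`e--Naber--Semola \cite{BNS}) There are complete manifolds of nonnegative Ricci curvature with infinitely generated fundamental groups.
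Their short bases are infinite.
Hence Theorem \ref{thm:main}(1) is false for nonnegative Ricci curvature.
\end{itemize}

\subsection{Main tools}\label{sec:tool}
We now outline the proof of Theorem \ref{thm:main}(1).
A short basis $\gamma_1,\dots,\gamma_r$ gives a strictly increasing chain of subgroups $\Gamma_j$.
As is familiar from growth estimates for groups, the ordered subproducts of the $\gamma_j$ then give $2^r$ distinct points of the orbit of $p$.
If all the $\gamma_j$ have comparable lengths, a packing estimate for these points yields $r=O(n\log n)$.
The difficulty is that the lengths may occupy many different scales.

Consider the example $\Gamma=\varepsilon\mathbb Z\times\mathbb Z$ acting on $\mathbb R^2$, where $\varepsilon\ll1$.
A short basis is $\gamma_1=(\varepsilon,0)$, $\gamma_2=(0,1)$.
The four subproducts form a thin rectangle, for which a packing estimate says nothing as $\varepsilon\to0$.
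However, we can obtain a square as follows:
\begin{enumerate}
\item take the images of $p$ and $\gamma_2p$ in the cylinder $\mathbb R^2/\Gamma_1$;
\item contract this pair toward $p$ along a minimal geodesic, by the factor $\varepsilon$;
\item replace each of the two points by two of its lifts to $\mathbb R^2$.
\end{enumerate}
In general, we alternate contracting and lifting through all the quotients $X/\Gamma_j$.
The outcome is a set of $2^r$ points in $X$ whose radius is only $O(r^2)$ times its separation (Proposition \ref{prop:conf}).

Two estimates are needed for this construction.
First, contraction must not make the ratio of radius to separation worse.
This is the usual monotonicity of packings (cf.\ \cite[\S3]{LN}).
Second, the two lifts of a point must be far apart, although the point no longer lies in the orbit of $p$.
This is an estimate of the type of the Monge--Mather shortening principle (cf.\ \cite[Ch.~8]{V}).
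We derive both from Lemma \ref{lem:seg}, which is a version of the distance estimate for gradient and radial curves due to Perelman--Petrunin \cite{PP}, \cite{Pet}.

For Theorem \ref{thm:main}(2), we enlarge $\mathbb Z^n$ repeatedly by half-lattice vectors.
Greedy enlargement of lattices goes back to Rogers \cite{R}, and the resulting tower resembles Construction D (\cite[Ch.~8]{CS}).
Our additional task is to control the lengths of the new vectors from both sides, so that every short basis has to pass through the whole tower.

\subsection{Remarks and Corollaries}\label{sec:rem}
We do not determine the optimal coefficient of $n\log_2n$ in Theorem \ref{thm:main}.
It lies between $1/\log_25\approx0.43$ and $2$.
For flat tori it is at most $1/2$ (Remark \ref{rem:tori}).

The fundamental group of a space of diameter $\le D$ is generated by loops of length $\le2D$.
Applying the above theorems to universal covers, we obtain the following.

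\begin{cor}\label{cor:gen}
There is an absolute constant $C$ such that the following hold for any $n$-dimensional Alexandrov space $M$:
\begin{enumerate}
\item If $M$ has nonnegative curvature, then every subgroup of $\pi_1(M)$ is generated by at most $Cn\log(2n)$ elements.
\item If $M$ has curvature $\ge-1$ and diameter $\le D$, then every short basis of $\pi_1(M)$ has at most $Cn\log(2n)\,e^{4nD}$ elements.
\end{enumerate}
\end{cor}

We make no claim that (1) is optimal.
The lower bound in Theorem \ref{thm:main}(2) concerns short bases and not arbitrary generating sets.

\begin{org}
In \S\ref{sec:pre}, we collect the comparison results that we use and define short bases.
In \S\ref{sec:con}, we prove the two estimates for contractions.
In \S\ref{sec:up}, we prove the upper bounds (Theorem \ref{thm:main}(1) and Theorem \ref{thm:neg}).
In \S\ref{sec:low}, which is independent of \S\ref{sec:con} and \S\ref{sec:up}, we construct the flat tori (Theorem \ref{thm:main}(2)).
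\end{org}

\section{Preliminaries}\label{sec:pre}

We write $d(x,y)$ for the distance, and $B(x,R)$ and $\bar B(x,R)$ for open and closed balls.
A set is \textit{$\delta$-separated} if its distinct points are at distance $\ge\delta$ from each other.

\subsection{Alexandrov spaces}\label{sec:alex}
Our references are \cite{BGP} and \cite{BBI}.
All Alexandrov spaces are complete, geodesic, and of finite dimension $n\ge1$.
They are locally contractible (\cite{Per}), and their universal covers are Alexandrov spaces with the same dimension and lower curvature bound.

Let $X$ be an $n$-dimensional Alexandrov space with curvature $\ge-1$.
We need three standard facts.
\begin{itemize}
\item[(A1)] (Hinge comparison) If minimal geodesics from $x$ to $y$ and from $x$ to $z$ have lengths $a$ and $b$ and make an angle $\theta$, then
\[\cosh d(y,z)\le\cosh a\cosh b-\sinh a\sinh b\cos\theta.\]
In particular, $d(y,z)\le a-b\cos\theta+o(b)$ as $z$ tends to $x$ along the second geodesic.
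\item[(A2)] (Adjacent angles) A minimal geodesic starting at an interior point of another one makes angles with its two halves that add up to $\pi$.
\item[(A3)] (Bishop--Gromov inequality) The $n$-dimensional Hausdorff measure $\vol$ is positive and finite on balls, and $\vol B(x,t)/V(t)$ is nonincreasing in $t$, where $V(t)=\int_0^t\sinh^{n-1}u\,du$.
\end{itemize}

\begin{lem}\label{lem:pack}
If $S\subset\bar B(p,R)$ is $\delta$-separated, then
\[\#S\le\left(\frac{2\sinh(2R+\delta/2)}\delta\right)^n.\]
If $X$ has nonnegative curvature, then $\#S\le(1+4R/\delta)^n$.
\end{lem}

\begin{proof}
We may assume that $S$ is finite and nonempty.
The balls $B(x,\delta/2)$, $x\in S$, are disjoint.
Let $x_0$ be the center of one of least volume.
All these balls lie in $B(x_0,2R+\delta/2)$, so (A3) gives $\#S\le V(2R+\delta/2)/V(\delta/2)$.
The first claim follows from $t^n\le nV(t)\le\sinh^nt$.
For the second, multiply the metric by $\varepsilon$ and let $\varepsilon\to0$.
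\end{proof}

\subsection{Short bases}\label{sec:short}
Let $\Gamma$ be a group of isometries of $X$ and fix $p\in X$.
The \textit{norm} of $g\in\Gamma$ is $|g|:=d(p,gp)$.
We call $\Gamma$ \textit{discrete} if, for each $L$, only finitely many of its elements have norm $\le L$.
This condition is independent of $p$.

\begin{dfn}[{\cite{G1}}]\label{dfn:short}
Let $\Gamma$ be discrete and let $\Gamma_0$ be the stabilizer of $p$, which is trivial for a free action.
As long as $\Gamma_{j-1}\neq\Gamma$, choose an element $\gamma_j\in\Gamma\setminus\Gamma_{j-1}$ of least norm and set $\Gamma_j:=\langle\Gamma_{j-1},\gamma_j\rangle$.
The resulting finite or infinite sequence $\gamma_1,\gamma_2,\dots$ is called a \textit{short basis} of $\Gamma$ at $p$.
\end{dfn}

A short basis of a fundamental group refers to its action on the universal cover.
We always write $\rho_j:=|\gamma_j|$.
By definition, $0<\rho_1\le\rho_2\le\cdots$ and
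\begin{equation}\label{eq:short}
|g|\ge\rho_j\quad\text{for all }g\in\Gamma\setminus\Gamma_{j-1}.
\end{equation}
Consequently, if $\gamma_1,\dots,\gamma_j$ are the members of norm $\le L$, then $\Gamma_j$ is the subgroup generated by all elements of $\Gamma$ of norm $\le L$.

\section{Contractions in quotient spaces}\label{sec:con}

In this section, we prove the two estimates described in \S\ref{sec:tool}.
Throughout, $X$ is an Alexandrov space with curvature $\ge-1$.

Let $A\subset X$ be a nonempty closed set.
An \textit{$A$-segment} is a minimal geodesic $\alpha:[0,1]\to X$ of constant speed $a\ge0$ such that $\alpha(0)\in A$ and $d(A,\alpha(1))=a$.
Then $d(A,\alpha(t))=ta$ for all $t\in[0,1]$.
The next lemma is the usual comparison for two geodesics from one point, except that they may start at different points of $A$.
We include a direct proof.

\begin{lem}[cf.\ {\cite{PP}, \cite{Pet}}]\label{lem:seg}
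Let $\alpha$ and $\beta$ be $A$-segments of length $\le R$, where $R>0$.
Then for any $t\in[0,1]$, we have
\[d(\alpha(t),\beta(t))\ge te^{-R}\,d(\alpha(1),\beta(1)).\]
\end{lem}

\begin{proof}
Let $a$ and $b$ be the lengths of $\alpha$ and $\beta$.
The function $\ell(t):=d(\alpha(t),\beta(t))$ is Lipschitz.
We show that
\begin{equation}\label{eq:ode}
\ell'(t)\le R\coth(tR)\,\ell(t)
\end{equation}
at every $t\in(0,1)$ where it is differentiable.
Then $\ell(t)/\sinh(tR)$ is nonincreasing on $(0,1]$, and the lemma follows from $\sinh(tR)\ge tR$ and $\sinh R\le Re^R$.

If $\ell(t)=0$, then $t$ is a minimum point and $\ell'(t)=0$.
Suppose $\ell=\ell(t)>0$ and join $x=\alpha(t)$ to $y=\beta(t)$ by a minimal geodesic.
Let $\theta$ be its angle with $\alpha|_{[t,1]}$ at $x$, and $\varphi$ its angle with $\beta|_{[t,1]}$ at $y$.
If $a=0$ or $b=0$, choose the corresponding angle arbitrarily.
Applying the second part of (A1) to the distances from the midpoint of this geodesic, we get
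\begin{equation}\label{eq:first}
\ell'(t)\le-a\cos\theta-b\cos\varphi.
\end{equation}
Since $tb=d(A,y)\le d(\alpha(0),y)$ and $ta=d(A,x)\le d(\beta(0),x)$, (A1) and (A2) give
\begin{align*}
-\sinh(ta)\sinh\ell\cos\theta&\le\cosh(ta)\cosh\ell-\cosh(tb),\\
-\sinh(tb)\sinh\ell\cos\varphi&\le\cosh(tb)\cosh\ell-\cosh(ta).
\end{align*}
These also hold when $a=0$ or $b=0$.
Set $w(u):=u/\sinh(tu)$ for $u>0$ and $w(0):=1/t$.
Multiply the two inequalities by $w(a)$ and $w(b)$, respectively, and add them.
Together with \eqref{eq:first}, this yields
\begin{align*}
\ell'(t)\sinh\ell\le{}&\bigl(w(a)\cosh(ta)+w(b)\cosh(tb)\bigr)(\cosh\ell-1)\\
&+\bigl(w(a)-w(b)\bigr)\bigl(\cosh(ta)-\cosh(tb)\bigr).
\end{align*}
The last term is nonpositive because $w$ is decreasing.
Moreover, $w(u)\cosh(tu)=u\coth(tu)$ is increasing in $u$.
Hence
\[\ell'(t)\le2R\coth(tR)\,\frac{\cosh\ell-1}{\sinh\ell}=2R\coth(tR)\tanh\frac\ell2,\]
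which implies \eqref{eq:ode}.
\end{proof}

Let $H$ be a discrete group of isometries of $X$ and $p\in X$.
We denote the distance between $H$-orbits and the Dirichlet domain by
\[d_H(x,y):=\min_{h\in H}d(x,hy),\qquad D_H:=\{x\in X\mid d(p,x)=d_H(p,x)\}.\]
Every $H$-orbit meets $D_H$.
For each $x\in X$, fix a minimal geodesic $\sigma_x:[0,1]\to X$ of constant speed from $p$ to $x$, and write $x_t:=\sigma_x(t)$.

\begin{prop}\label{prop:con}
For any $x,y\in D_H\cap\bar B(p,R)$ and $t\in[0,1]$, the following hold:
\begin{enumerate}
\item $d_H(x_t,y_t)\ge te^{-R}\,d_H(x,y)$;
\item $d(x_t,hx_t)\ge(1-t)e^{-R}\,|h|$ for all $h\in H$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), take $A=Hp$.
Since $x,y\in D_H$, the curves $\sigma_x$ and $h\sigma_y$ are $A$-segments for any $h\in H$.
By Lemma \ref{lem:seg},
\[d(x_t,hy_t)\ge te^{-R}\,d(x,hy)\ge te^{-R}\,d_H(x,y).\]
Taking the minimum over $h$ gives (1).

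For (2), take $A=Hx$ instead.
Since $d(A,hp)=d(A,p)=d(x,p)$, the curves $u\mapsto\sigma_x(1-u)$ and $u\mapsto h\sigma_x(1-u)$ are $A$-segments.
They end at $p$ and $hp$, respectively.
Lemma \ref{lem:seg} at the parameter $u=1-t$ gives (2).
\end{proof}

\begin{rem}\label{rem:mirror}
The factor $1-t$ in (2) cannot be improved.
Indeed, let $H$ be generated by a reflection $h$ of $\mathbb R^n$, and let $x$ be the point of the mirror closest to $p$.
Then $d(x_t,hx_t)=(1-t)|h|$.
For this reason, in the next section we contract slightly even when two consecutive generators have the same norm.
\end{rem}

\section{Upper bounds for short bases}\label{sec:up}

This section contains the proofs of Theorem \ref{thm:main}(1) and Theorem \ref{thm:neg}.
Both rest on the following proposition.
Note that its conclusion does not involve the ratios $\rho_{j+1}/\rho_j$.

\begin{prop}\label{prop:conf}
Let $X$ be an Alexandrov space with curvature $\ge-1$ and $\Gamma$ a discrete group of isometries of $X$.
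Let $\gamma_1,\dots,\gamma_r$ be the first $r\ge2$ members of a short basis of $\Gamma$ at $p$, and set $\eta:=r\rho_r$.
Then $\bar B(p,r\rho_1)$ contains a $\delta$-separated set of $2^r$ points, where
\[\delta=e^{-1-r\eta}\,\frac{\rho_1}r.\]
\end{prop}

\begin{proof}
Write $d_j:=d_{\Gamma_j}$, so that $d\ge d_0\ge d_1\ge\cdots\ge d_r$.
Set
\[\lambda:=\left(1-\frac1r\right)e^{-\eta},\qquad\delta_j:=\lambda^{r-j}e^{-\eta}\,\frac{\rho_j}r.\]
By reverse induction on $1\le j\le r$, we construct a set $S_j\subset X$ such that
\begin{itemize}
\item[(a)] $\#S_j=2^{r-j+1}$;
\item[(b)] $S_j\subset\bar B(p,(r-j+1)\rho_j)$;
\item[(c)] $d_{j-1}(x,y)\ge\delta_j$ for any distinct $x,y\in S_j$.
\end{itemize}
Since $(1-1/r)^{r-1}\ge e^{-1}$, we have $\delta_1\ge\delta$, so $S_1$ will be the required set.

For $j=r$, take $S_r:=\{p,\gamma_rp\}$.
If $h\in\Gamma_{r-1}$, then $h\gamma_r\notin\Gamma_{r-1}$.
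Hence \eqref{eq:short} gives $d_{r-1}(p,\gamma_rp)\ge\rho_r\ge\delta_r$, and (a)--(c) hold.

Suppose that $S_{j+1}$ has been constructed, where $1\le j\le r-1$.
Replace each of its points by a point of the same $\Gamma_j$-orbit closest to $p$.
This does not change $d_j$ and does not increase the distance from $p$.
Thus $S_{j+1}$ still satisfies (a)--(c), and now
\[S_{j+1}\subset D_{\Gamma_j}\cap\bar B(p,\eta).\]
We define
\[t:=\left(1-\frac1r\right)\frac{\rho_j}{\rho_{j+1}},\qquad S_j:=\bigcup_{x\in S_{j+1}}\{x_t,\gamma_jx_t\}.\]
For $x\in S_{j+1}$, we have $d(p,x_t)\le t(r-j)\rho_{j+1}\le(r-j)\rho_j$.
Therefore
\[d(p,\gamma_jx_t)\le d(p,\gamma_jp)+d(p,x_t)\le(r-j+1)\rho_j,\]
which proves (b).

It remains to check the separation.
First let $x,y\in S_{j+1}$ be distinct, and take $x'\in\{x_t,\gamma_jx_t\}$ and $y'\in\{y_t,\gamma_jy_t\}$.
By Proposition \ref{prop:con}(1) for $H=\Gamma_j$,
\[d_{j-1}(x',y')\ge d_j(x',y')=d_j(x_t,y_t)\ge te^{-\eta}\delta_{j+1}=\delta_j.\]
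Next consider the two points coming from the same $x\in S_{j+1}$.
For any $h\in\Gamma_{j-1}$, we have $h\gamma_j\in\Gamma_j\setminus\Gamma_{j-1}$.
Proposition \ref{prop:con}(2), together with \eqref{eq:short} and $1-t\ge1/r$, gives
\[d(x_t,h\gamma_jx_t)\ge(1-t)e^{-\eta}\,|h\gamma_j|\ge e^{-\eta}\,\frac{\rho_j}r\ge\delta_j.\]
Thus $d_{j-1}(x_t,\gamma_jx_t)\ge\delta_j$.
In particular, all the points listed in the definition of $S_j$ are distinct.
This proves (a) and (c).
\end{proof}

We fix the integer
\[s:=4nk,\quad\text{where}\quad k:=\lceil\log_2(16n)\rceil\ge4.\]
Since $2^k\ge16n$ and $2^k\ge4k$, we have $2^{2k}\ge64nk>9s$.
Raising this to the power $2n$ gives
\begin{equation}\label{eq:s}
2^s>(81s^2)^n.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
The case $r=1$ is trivial, and there is nothing to bound if the short basis is empty.
Suppose that it has at least $r\ge2$ members.
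Multiplying the metric by $\varepsilon>0$ preserves nonnegative curvature and the short basis, and replaces $\eta$ by $\varepsilon\eta$.
Proposition \ref{prop:conf} and Lemma \ref{lem:pack}, applied to the rescaled space, give
\[2^r\le\left(1+4r^2e^{1+\varepsilon r\eta}\right)^n.\]
Letting $\varepsilon\to0$, we obtain
\[2^r\le(1+4er^2)^n\le(12r^2)^n.\]
By \eqref{eq:s}, this fails for $r=s$.
Hence the short basis is finite and its size $r$ is less than $s$.
Substituting this back, we conclude that
\[r\le n\log_2(12s^2)=2n\log_2n+O(n\log\log n).\qedhere\]
\end{proof}

For curvature $\ge-1$, Proposition \ref{prop:conf} controls the very short generators.
The others are counted by using their products.

\begin{proof}[Proof of Theorem \ref{thm:neg}]
Let $r$ be the number of members of norm $\le L$, which is finite by discreteness.
We must show that $r\le3se^{2nL}$, and we may assume that $r\ge2s$.

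First we claim that $\rho_s>s^{-2}$.
Otherwise, apply Proposition \ref{prop:conf} to $\gamma_1,\dots,\gamma_s$.
Since $\eta\le1/s$, we obtain a $\delta$-separated set of $2^s$ points in $\bar B(p,R)$, where
\[R=s\rho_1\le\frac1s\le\frac1{16},\qquad\delta=\frac{\rho_1}{e^2s}.\]
As $2R+\delta/2\le1$ and $\sinh u\le2u$ on $[0,1]$, Lemma \ref{lem:pack} gives
\[2^s\le(2+8e^2s^2)^n\le(81s^2)^n,\]
contrary to \eqref{eq:s}.

Set $m:=r-s\ge s$.
For each subset $I\subset\{s+1,\dots,r\}$ with $s$ elements, let $g_I$ be the product of the $\gamma_i$, $i\in I$, with indices decreasing from left to right.
Then $g_Ip\in\bar B(p,sL)$.
Let $I\neq J$ be two such subsets, and let $j$ be the largest index that lies in exactly one of them, say in $J$.
After cancelling the common factors, we can write
\[g_I^{-1}g_J=u^{-1}\gamma_jv\quad\text{with}\quad u,v\in\Gamma_{j-1}.\]
This element is not in $\Gamma_{j-1}$, so \eqref{eq:short} gives $d(g_Ip,g_Jp)\ge\rho_j>s^{-2}$.
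Lemma \ref{lem:pack} with $R=sL$ and $\delta=s^{-2}$, followed by \eqref{eq:s}, yields
\[\left(\frac ms\right)^s\le\binom ms\le\left(3s^2e^{2sL}\right)^n\le2^se^{2nsL}.\]
Therefore $m\le2se^{2nL}$ and $r=m+s\le3se^{2nL}$.
\end{proof}

\section{Short bases of flat tori}\label{sec:low}

In this section, we construct the tori of Theorem \ref{thm:main}(2).
Here a lattice is a discrete subgroup of $\mathbb R^n$ of rank $n$.
It acts by translations, so the norm of an element is its Euclidean length at any base point.

\begin{lem}\label{lem:lat}
Let $\Lambda\subset\mathbb R^n$ be a lattice generated by vectors of length $\le\ell$.
Then there is a lattice $\Lambda'$ with $\Lambda\subset\Lambda'\subset\frac12\Lambda$ satisfying the following:
\begin{enumerate}
\item every vector of $\Lambda'\setminus\Lambda$ has length $>\ell$;
\item $\Lambda'$ is generated by vectors of length $\le\frac{\sqrt5}2\ell$;
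\item every coset of $\Lambda'$ in $\frac12\Lambda$ contains a vector of length $\le\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
There are finitely many lattices between $\Lambda$ and $\frac12\Lambda$, and $\Lambda$ itself satisfies (1) and (2).
Let $\Lambda'$ be maximal among those satisfying (1) and (2), and set $f(x):=d(x,\Lambda')^2$.

Let $x\in\mathbb R^n$ and $v\in\Lambda$.
If $y$ is a shortest vector of $x+\Lambda'$, then both $y+v/2$ and $y-v/2$ lie in $x+v/2+\Lambda'$.
The parallelogram law gives
\begin{equation}\label{eq:par}
f(x+v/2)\le f(x)+|v|^2/4.
\end{equation}
Suppose that (3) fails, so that $f>\ell^2$ at some point of $\frac12\Lambda$.
This point can be reached from $0$ by steps $v/2$ with $v\in\Lambda$ and $|v|\le\ell$.
By \eqref{eq:par}, the first point $x$ on the way with $f(x)>\ell^2$ satisfies $f(x)\le5\ell^2/4$.
Since $2x\in\Lambda$, the set $\Lambda'\cup(x+\Lambda')$ is a lattice in $\frac12\Lambda$.
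It satisfies (1) because $f(x)>\ell^2$, and (2) because $f(x)\le5\ell^2/4$.
This contradicts the maximality of $\Lambda'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Set $k:=\lfloor\log_5n\rfloor$ and $\ell_i:=(5/4)^{i/2}$.
Starting from $\Lambda_0:=\mathbb Z^n$, we obtain $\Lambda_{i+1}$ by applying Lemma \ref{lem:lat} to $\Lambda_i$ and $\ell_i$.
Thus
\[\mathbb Z^n=\Lambda_0\subset\Lambda_1\subset\dots\subset\Lambda_k,\qquad\Lambda_i\subset2^{-i}\mathbb Z^n.\]
We show that $\mathbb R^n/\Lambda_k$ is the desired torus.

By Lemma \ref{lem:lat}(1) and (2), the vectors of $\Lambda_k$ of length $\le\ell_i$ generate exactly $\Lambda_i$.
Hence, for any short basis of $\Lambda_k$, every $\Lambda_i$ occurs among the subgroups $\Gamma_j$ (see \S\ref{sec:short}).
The first $n$ members are the coordinate vectors, up to sign and order, and they generate $\Lambda_0$.
Since $2\Lambda_{i+1}\subset\Lambda_i$, each later step has index $[\Gamma_j:\Gamma_{j-1}]=2$.
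Therefore the size of the short basis is
\begin{equation}\label{eq:size}
r=n+\log_2[\Lambda_k:\Lambda_0]=(k+1)n-\sum_{i=0}^{k-1}\log_2N_i,
\end{equation}
where $N_i:=[\frac12\Lambda_i:\Lambda_{i+1}]$.

It remains to estimate $N_i$.
By Lemma \ref{lem:lat}(3) and $\frac12\Lambda_i\subset2^{-i-1}\mathbb Z^n$, we have
\[N_i\le\#\left\{z\in\mathbb Z^n\;\middle|\;|z|^2\le4^{i+1}\ell_i^2=4\cdot5^i\right\}.\]
Set $q:=5^i/n$, so that $q\le5^{i-k}\le1/5$.
Then
\[N_i\,q^{4qn}\le\sum_{z\in\mathbb Z^n}q^{|z|^2}\le\Bigl(\sum_{m\in\mathbb Z}q^{|m|}\Bigr)^n=\left(\frac{1+q}{1-q}\right)^n\le e^{3qn},\]
that is, $\ln N_i\le nq\,(4\ln(1/q)+3)$.
The right-hand side is increasing in $q$ on $(0,1/5]$.
Hence
\[\sum_{i=0}^{k-1}\ln N_i\le n\sum_{m=1}^\infty\frac{4m\ln5+3}{5^m}=\frac{5\ln5+3}4\,n<(4\ln2)\,n.\]
Combining this with \eqref{eq:size}, we obtain $r\ge(k+1)n-4n\ge n\log_5n-4n$.
\end{proof}

\begin{rem}\label{rem:tori}
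For any lattice $\Lambda\subset\mathbb R^n$, the classical index estimate from the geometry of numbers gives $r\le n+\frac n2\log_2n$.
Indeed, the $n$ members of a short basis that raise the rank realize the successive minima of $\Lambda$.
By Minkowski's second theorem and Hadamard's inequality, they generate a sublattice $\Lambda'$ of index $\le n^{n/2}$.
Any other member $\gamma_j$ lies in the linear span of $\Gamma_{j-1}$, which meets $\Lambda'+\Gamma_{j-1}$ exactly in $\Gamma_{j-1}$.
Thus $\Lambda'+\Gamma_{j-1}$ has index at least $2$ in $\Lambda'+\Gamma_j$, and there are at most $\frac n2\log_2n$ such members.
We do not know whether flat tori are asymptotically extremal in Theorem \ref{thm:main}(1).
\end{rem}

\end{document}
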